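# Which tensor series are signatures? A Paley–Wiener theorem for rough paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the range of the signature map over $\mathbb R^d$, answering a problem of Hambly and Lyons. A group-like series is the signature of a rectifiable path if and only if its $n$-th level is $O(C^n/n!)$ for some $C$. For $p>1$, Lyons' factorial decay does not characterise the signatures of $p$-rough paths, but an explicit refinement of it does. We also give exact formulas for the $p$-variation, Hölder and Riesz-type norms of a rough path in terms of signature coefficients, and we solve the bounded moment problem for expected signatures.

## 1. The problem and previous results

Friz and Prömel [FP] introduced a scale of rough path spaces $V^{\delta,r}$ joining $1/\delta$-variation to $\delta$-Hölder regularity, and showed that the Itô–Lyons map respects it. Friz and Seeger [FS] then treated the Besov scale. These theorems pass from the regularity of a path to estimates on its effects. We study the converse. The endpoint of every equation driven by a path is determined by its signature. Which estimates on a formal series force it to be the signature of a path of given regularity?

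Hambly and Lyons [HL, §1] posed this as follows:

> Identify those elements of the tensor algebra that are signatures of paths and relate properties of the paths (for example their smoothness) to the behaviour of the coefficients in the signature.

Boedihardjo, Geng and Wang [BGW, §1.3, Question 4] list the first part as open even for paths of bounded variation, and suggest factorial decay as the natural condition. The best previous results are these.

- **Algebra and uniqueness.** Signatures are group-like, and at each finite level there is no other constraint (Chen, Chow; see [FV]). A signature determines its path up to tree-like equivalence [HL, BGLY], and the reduced path can be reconstructed from it [Ge].
- **Necessary conditions.** Lyons [L] proved the decay $C^n/(n!)^{1/p}$. Boedihardjo [B] proved Gubinelli's conjectured refinement [G2] for integrals indexed by rooted trees.
- **A metric description.** Le Donne and Züst [LZ] showed that the signatures of rectifiable paths are the series whose truncations have bounded Carnot–Carathéodory norms. These norms are themselves defined by minimising over paths.
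- **Length.** Medwed [M] recently proved the length conjecture of [CLN]: the signature $g$ of a reduced path of length $L$ satisfies $\|n!\,g_n\|^{1/n}\to L$.

The reconstruction and length theorems assume that a path exists. To my knowledge, no growth condition on the coefficients was known to produce one.

## 2. Results

Let $\mathcal W$ be the real span of the words in $d$ letters, with empty word $\emptyset$. We write $uv$ for concatenation, $u\diamond v$ for the shuffle product, and $|u|$ for the degree of a homogeneous element. A real tensor series $g=(g_n)$ is a linear functional on $\mathcal W$, and we write $u(g)=\langle g,u\rangle$. It is *group-like* if $\emptyset(g)=1$ and $(u\diamond v)(g)=u(g)v(g)$. Such series form a group $\mathcal G$, with truncations $\pi_N:\mathcal G\to G^N$.

For $1\le p<\infty$, a *$p$-rough path* means a weakly geometric one: a continuous path $\mathbf X:[0,1]\to G^{\lfloor p\rfloor}$ of finite $p$-variation. For $p=1$ this is a rectifiable path in $\mathbb R^d$. We write $S_t\in\mathcal G$ for its signature on $[0,t]$, and $S_{s,t}=S_s^{-1}S_t$. Its *signature* is $S_1$.

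Call $u\in\mathcal W$ **series-parallel** if it is built from $\emptyset$ and letters using concatenations and shuffles. Let $\#u$ be the sum of its coefficients, which are nonnegative integers, and put
$$\operatorname{vol}(u)=\#u/|u|!\in(0,1].$$
Then
$$\operatorname{vol}(u\diamond v)=\operatorname{vol}(u)\operatorname{vol}(v),\qquad \operatorname{vol}(uv)=\binom{|u|+|v|}{|u|}^{-1}\operatorname{vol}(u)\operatorname{vol}(v).\tag{1}$$

**Theorem A (the range of the signature).** *Let $1\le p<\infty$. A series $g\in\mathcal G$ is the signature of a $p$-rough path if and only if there is a constant $C$ such that*
$$|u(g)|\le C^{|u|}\operatorname{vol}(u)^{1/p}\quad\text{for every series-parallel }u.\tag{2}$$
*The least such $C$ is comparable to the infimum of $\|\mathbf X\|_{p\text{-var}}$ over paths with signature $g$, with constants depending only on $p$ and $d$.*

For words, (2) is Lyons' estimate. For rooted trees it is the Gubinelli–Boedihardjo estimate. Its necessity in general is new, and its sufficiency is new for every $p$. For $p=1$, words are enough.

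**Theorem B (rectifiable paths).** *Give $\mathbb R^d$ any norm, and give its tensor powers any norms between the injective and projective ones. A series $g\in\mathcal G$ is the signature of a rectifiable path if and only if*
$$L:=\limsup_{n\to\infty}\|n!\,g_n\|^{1/n}<\infty .$$
*The shortest such path has length $L$.*

The new part of Theorem B is existence. The value of the length then also follows from [M]. The decay hypothesis cannot be weakened at all.

**Proposition C (sharpness).** *Let $d\ge2$, and let $a_n>0$ satisfy $a_n^{1/n}\to\infty$. There is $g\in\mathcal G$ with $\|g_n\|_{\ell^1}\le a_n/n!$ for all $n\ge1$ which is not the signature of a $p$-rough path for any $p$.*

In particular, Lyons' estimate alone is insufficient for every $p>1$.

We turn to the second part of the Hambly–Lyons problem. For $F=(F_0,\dots,F_k)\in\mathcal W^{k+1}$ define the growth rate
$$\rho_g(F)=\sup\ \limsup_{m\to\infty}\Big|\big\langle g,\ (w_0\diamond F_0^{\diamond m})\,i_1\,(w_1\diamond F_1^{\diamond m})\cdots i_k\,(w_k\diamond F_k^{\diamond m})\big\rangle\Big|^{1/m}.$$
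The supremum is over words $w_j$ and letters $i_j$. Allowing arbitrary $w_j\in\mathcal W$ does not change it. Call a rough path *reduced* if $t\mapsto S_t$ is injective.

**Theorem D (regularity from coefficients).** *If $g$ is the signature of a reduced $p$-rough path, then for every $F$,*
$$\rho_g(F)=\max_{0=t_0\le t_1\le\dots\le t_{k+1}=1}\ \prod_{j=0}^k|F_j(S_{t_j,t_{j+1}})|.$$

This gives exact formulas for the $p$-variation and for every norm on the Friz–Prömel scale (Corollary 7).

**Theorem E (moment problem).** *A linear functional $\varphi$ on $\mathcal W$ is the expected signature of a random $p$-rough path with deterministically bounded $p$-variation if and only if $\varphi(\emptyset)=1$, $\varphi(v\diamond v)\ge0$ for all $v\in\mathcal W$, and $\varphi$ satisfies (2).*

**Method and credit.** From $g$ alone we construct distributions that play the role of iterated integrals of one-forms. Unitarity shows that they live on real space. An integration-by-parts identity forces their supports to contain arbitrarily fine chains from $1$ to $g$, and these chains converge to the path.

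Unitary developments of signatures were used in [CL], exponential one-forms in [BGW], and localised one-forms in [LQ, Ge]. Medwed [M] uses shuffle powers to detect the support of measures attached to a given rectifiable path, and Lemmas 2 and 3 are of that kind. Section 5 uses Gubinelli's controlled paths [G1].

## 3. Standard facts

The first three facts are in [FV, Chapters 7–9].

**Transfer.** Every element of $G^N$ is the truncated signature of a Lipschitz path. Hence a polynomial identity in finitely many coordinates holds on $\mathcal G$ if it holds for signatures of Lipschitz paths.

**Extension.** For a $p$-rough path, $S$ is the unique lift to $\mathcal G$, started at $1$, whose truncations are all continuous with finite $p$-variation. It satisfies $|w(S_{s,t})|\le c_{p,d,|w|}\|\mathbf X\|_{p\text{-var};[s,t]}^{|w|}$.

**Approximation.** There are Lipschitz paths whose lifts have uniformly bounded $p$-variation and converge uniformly to $S$ in each coordinate.

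**Paley–Wiener–Schwartz** [S, Chapter VII]. An entire function on $\mathbb C^n$ that is $O(e^{R\sum|\zeta_j|})$ and has polynomial growth on $\mathbb R^n$ is the Fourier transform of a distribution supported in $[-R,R]^n$.

We also use that polynomials are dense in $C^\infty(\mathbb R^n)$.

For a Lipschitz path $\gamma$, Fubini's theorem gives, with $t_0=s$ and $t_{k+1}=t$,
$$(u_0i_1u_1\cdots i_ku_k)(S_{s,t})=\int_{s<t_1<\dots<t_k<t}\prod_{j=0}^k u_j(S_{t_j,t_{j+1}})\,d\gamma^{i_1}_{t_1}\cdots d\gamma^{i_k}_{t_k}.\tag{3}$$

Finally, for $b_j\ge0$ and $1\le r\le\infty$, the weighted AM–GM inequality gives
$$\|(b_j)\|_{\ell^r}=\sup\Big(\prod_j b_j^{n_j}(n/n_j)^{n_j/r}\Big)^{1/n}.\tag{4}$$
Here the $n_j\ge0$ are integers, $n=\sum n_j>0$, and factors with $n_j=0$ equal $1$. For finite $r$ the supremum is approached as $n_j/n\to b_j^r/\sum b_l^r$. It is unchanged if each $n_j$ must be a multiple of a prescribed positive integer.

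## 4. Construction of the path

In this section $g\in\mathcal G$ satisfies (2). We prove that it is a signature.

### 4.1 Distributions attached to $g$

Fix $N\ge1$, and let $\mathcal A$ be the set of words of lengths $1,\dots,N$. Identify $E=\mathbb R^{\mathcal A}$ with the group of truncated series with constant term $x^\emptyset=1$. Its operations are polynomial, its identity is the origin, and it contains $G^N$. Put
$$\|x\|_N=\max_{a\in\mathcal A}|x^a|^{1/|a|}.$$
Let $P\mapsto P^\flat$ be the algebra homomorphism from polynomials on $E$ to $(\mathcal W,\diamond)$ that sends $x^a$ to $a$.

For a word $\mathbf i=i_1\cdots i_k$, define a linear functional on polynomials on $E^k$ by
$$T^{\mathbf i}(P_1\otimes\dots\otimes P_k)=U_k(g),\qquad U_0=\emptyset,\quad U_j=(U_{j-1}\diamond P_j^\flat)\,i_j .$$
For $k=0$ it is the identity on scalars. If $g$ is the signature of a Lipschitz path $\gamma$ and $x_t=\pi_NS_t$, then
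$$T^{\mathbf i}(P)=\int_{t_1<\dots<t_k}P(x_{t_1},\dots,x_{t_k})\,d\gamma^{i_1}_{t_1}\cdots d\gamma^{i_k}_{t_k}.\tag{5}$$

**Lemma 1.** *$T^{\mathbf i}$ extends to a compactly supported distribution on $E^k$, with support in $(G^N)^k$. For real $\xi$, its Fourier transform satisfies $|\hat T^{\mathbf i}(\xi)|\le c(1+|\xi|)^{pk}$, where $c=c(C,p,d,N,k)$.*

*Proof.* We may assume $C\ge1$ and $k\ge1$.

*Exponential type.* If the $P_j$ are monomials of total degree $m$, then $U_k$ is series-parallel of degree at most $Nm+k$. Hence
$$|T^{\mathbf i}(x^\beta)|\le C^{N|\beta|+k}\tag{6}$$
for every multi-index $\beta$. So $\hat T^{\mathbf i}(\zeta):=\sum_\beta(\mathrm i\zeta)^\beta T^{\mathbf i}(x^\beta)/\beta!$ is entire of exponential type. We must bound it on real space.

*Unitarity.* Define a series $\tilde g$ over the alphabet $\mathcal A$ as follows. For $a_j=w_jl_j\in\mathcal A$, with last letter $l_j$, set
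$$\tilde g_{a_1,\dots,a_m}=T^{l_1\cdots l_m}(x^{w_1}\otimes\dots\otimes x^{w_m}).$$
For a Lipschitz path, $dx^{wl}=x^w\,d\gamma^l$, so $\tilde g$ is the signature of the $E$-valued path $x$. By transfer, $\tilde g$ is always group-like. By (1), the tensors defining it satisfy $\operatorname{vol}(U_j)\le\operatorname{vol}(U_{j-1})/j$. Therefore
$$|\tilde g_{a_1,\dots,a_m}|\le C^{Nm}/(m!)^{1/p}.$$

For a family of square matrices $M=(M_a)_{a\in\mathcal A}$, it follows that $\tilde g(M)=\sum\tilde g_{a_1,\dots,a_m}M_{a_1}\cdots M_{a_m}$ converges absolutely, and
$$\|\tilde g(M)\|\le\exp\big(c\,(1+\max_a\|M_a\|)^p\big).$$
The inverse of a group-like series is obtained by reversing words and multiplying level $m$ by $(-1)^m$. Since $\tilde g$ is real, $\tilde g(M)$ is therefore unitary whenever all the $M_a$ are skew-Hermitian.

*Growth on real space.* Let $\xi=(\xi_1,\dots,\xi_k)\in E^k$, and put $\eta_j=\xi_{j+1}+\dots+\xi_k$ for $0\le j\le k$. With matrix units $\mathsf E_{j,l}$ indexed by $0,\dots,k$, set
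$$D_a=\mathrm i\operatorname{diag}(\eta_0^a,\dots,\eta_k^a),\qquad B_a=\sum_{j:\ i_j=a}(\mathsf E_{j-1,j}-\mathsf E_{j,j-1}),\qquad f(z)=\tilde g(D+zB)_{0,k}.$$

The coefficient of $z^k$ in $f$ is $\hat T^{\mathbf i}(\xi)$. Indeed, to pass from index $0$ to index $k$ with $k$ factors $B$, each must raise the index by one. So for a Lipschitz path the coefficient is
$$\int_{t_1<\dots<t_k}\exp\Big(\mathrm i\sum_{j=0}^k\eta_j\cdot(x_{t_{j+1}}-x_{t_j})\Big)\,d\gamma^{i_1}_{t_1}\cdots d\gamma^{i_k}_{t_k},$$
and the sum in the exponent equals $\sum_j\xi_j\cdot x_{t_j}$. Transfer, applied to each Taylor coefficient in $\xi$, gives the general case.

Now $f$ is entire, $|f|\le1$ on $\mathbb R$, and $|f|\le e^H$ on the unit disc, where $H=c'(1+|\xi|)^p\ge1$. The maximum principle on the upper and lower half-discs gives
$$\log|f(z)|\le\frac{2H}{\pi}\Big|\arg\frac{1+z}{1-z}\Big|\le2H|z|\qquad(|z|\le\tfrac12).$$
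Cauchy's estimate on $|z|=1/(2H)$ yields $|\hat T^{\mathbf i}(\xi)|\le e\,(2H)^k$. The Paley–Wiener–Schwartz theorem now provides the distribution.

Finally, $G^N$ is the common zero set of the polynomials $P=x^vx^w-(v\diamond w)(x)$ with $|v|+|w|\le N$. These have $P^\flat=0$. Hence $P(x_j)\,T^{\mathbf i}=0$ for each $j$, which proves the claim about the support. ∎

Let
$$\Sigma_k=\bigcup_{|\mathbf i|=k}\operatorname{supp}T^{\mathbf i},$$
a compact set. A **chain** is a sequence $(x_0,\dots,x_{k+1})$ with $x_0=1$, $x_{k+1}=\pi_Ng$ and $(x_1,\dots,x_k)\in\Sigma_k$. In particular, $(1,\pi_Ng)$ is a chain.

### 4.2 Chains have bounded $p$-variation

**Lemma 2.** *If $T$ is a compactly supported distribution and $P$ is a real polynomial, then*
$$\max_{\operatorname{supp}T}|P|=\sup_Q\ \limsup_{m\to\infty}|T(QP^m)|^{1/m},$$
*where $Q$ ranges over polynomials and an empty maximum is $0$.*

*Proof.* Call the right side $\rho$. Since $T$ has finite order, $\rho\le\sup_U|P|$ for every neighbourhood $U$ of the support. This proves one inequality.

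Conversely, the push-forward $P_*(QT)$ is a compactly supported distribution on $\mathbb R$ with moments $O((\rho+\varepsilon)^m)$ for every $\varepsilon>0$. By Paley–Wiener–Schwartz it is supported in $[-\rho,\rho]$. If $\psi$ is smooth and vanishes near this interval, then $T(Q\cdot\psi\circ P)=0$ for all $Q$. By density, $(\psi\circ P)\,T=0$. Thus $|P|\le\rho$ on $\operatorname{supp}T$. ∎

**Lemma 3.** *Let $(x_0,\dots,x_{k+1})$ be a chain, let $0=j_0<\dots<j_{l+1}=k+1$, and put $\Delta_s=x_{j_s}^{-1}x_{j_{s+1}}$. For all real polynomials $F_0,\dots,F_l$ on $E$,*
$$\prod_{s=0}^l|F_s(\Delta_s)|\le\rho_g(F_0^\flat,\dots,F_l^\flat).\tag{7}$$
*Moreover,*
$$\sum_{s=0}^l\|\Delta_s\|_N^p\le C^p.\tag{8}$$

*Proof.* Keep $x_0$ and $x_{k+1}$ fixed, and regard $P=\prod_sF_s(\Delta_s)$ as a polynomial in $x_1,\dots,x_k$. The polynomials on $E^k$ are spanned by the products $Q=\prod_{j=0}^kQ_j(x_j^{-1}x_{j+1})$. For such a $Q$, put
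$$v_s=Q^\flat_{j_s}\,i_{j_s+1}\,Q^\flat_{j_s+1}\cdots i_{j_{s+1}-1}\,Q^\flat_{j_{s+1}-1}.$$
Then
$$T^{\mathbf i}(QP^m)=\big\langle g,\ \big(v_0\diamond (F_0^\flat)^{\diamond m}\big)\,i_{j_1}\cdots i_{j_l}\,\big(v_l\diamond(F_l^\flat)^{\diamond m}\big)\big\rangle.\tag{9}$$
For Lipschitz paths this follows from (5) and (3), by integrating first over the unselected times. Both sides are polynomial in $g$, so transfer applies. The $v_s$ do not depend on $m$, and Lemma 2 gives (7).

For (8), choose $a_s\in\mathcal A$ attaining the maximum that defines $\|\Delta_s\|_N$. Take $F_s=(x^{a_s})^{n_s/|a_s|}$, where $n_s$ is a multiple of $|a_s|$ and $n=\sum n_s>0$. Each tensor in the definition of $\rho_g$ is then series-parallel of degree $mn+O(1)$. By (1), its volume is at most
$$\prod_s(mn_s+O(1))!\,\big/\,(mn+O(1))!\,.$$
So (2), (7) and Stirling's formula give
$$\prod_s\|\Delta_s\|_N^{n_s}\le C^n\prod_s(n_s/n)^{n_s/p}.$$
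Now apply (4). ∎

### 4.3 There are arbitrarily fine chains

**Lemma 4.** *For every $\varepsilon>0$ there is a chain with $\|x_j^{-1}x_{j+1}\|_N\le\varepsilon$ for all $j$.*

*Proof.* Let $(x_0,\dots,x_k,\pi_Ng)$ be a chain whose last step has norm greater than $\varepsilon$. We claim that $(x_0,\dots,x_k,y,\pi_Ng)$ is a chain for some $y$ in the compact set
$$\mathbb S=\{y\in E:\|x_k^{-1}y\|_N=\varepsilon\}.$$

Consider the vector fields $V_i=\sum_{|w|<N}y^w\,\partial/\partial y^{wi}$ on $E$. Along a Lipschitz path, $d\chi(x_t)=\sum_iV_i\chi(x_t)\,d\gamma^i_t$. Integrating over the last time in (5) gives
$$\sum_{i=1}^dT^{\mathbf i\,i}(\phi\otimes V_i\chi)=T^{\mathbf i}\Big(\phi(y_1,\dots,y_k)\big(\chi(\pi_Ng)-\chi(y_k)\big)\Big),\tag{10}$$
where $y_0=1$ if $k=0$. For polynomial $\phi,\chi$ this holds for our $g$ by transfer. By Lemma 1 and density, it holds for all smooth $\phi,\chi$.

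Suppose the claim fails. By compactness, there are neighbourhoods $U$ of $(x_1,\dots,x_k)$ and $U'$ of $\mathbb S$ such that $U\times U'$ misses $\Sigma_{k+1}$. Mollify the indicator of $\{y:\|x_k^{-1}y\|_N>\varepsilon\}$ at a small scale. This gives a smooth $\chi$ with
$$\operatorname{supp}d\chi\subset U',\qquad \chi=0\text{ near }x_k,\qquad\chi(\pi_Ng)=1.$$
Since $(x_1,\dots,x_k)\in\Sigma_k$, there are $\mathbf i$ and $\phi\in C_c^\infty(U)$ such that $T^{\mathbf i}(\phi)\ne0$ and $\chi(y_k)=0$ on $\operatorname{supp}\phi$. (For $k=0$ take $\phi=1$.) The left side of (10) is then zero, while the right side is $T^{\mathbf i}(\phi)$. This contradiction proves the claim.

Start from $(1,\pi_Ng)$ and apply the claim as long as the last step exceeds $\varepsilon$. After $k$ insertions, (8) gives $k\varepsilon^p\le C^p$. So the process stops. ∎

### 4.4 Passing to the limit

For each $N$, take a chain from Lemma 4 with $\varepsilon=1/N$. Let $\omega(j)$ be the maximum of $\sum_s\|x_{j_s}^{-1}x_{j_{s+1}}\|_N^p$ over increasing sequences of indices from $0$ to $j$. Put
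$$\tau_j=\frac{\omega(j)+j/(k+1)}{\omega(k+1)+1}.$$
Then $0=\tau_0<\dots<\tau_{k+1}=1$. By (8), for $j\le l$,
$$\|x_j^{-1}x_l\|_N^p\le\omega(l)-\omega(j)\le(C^p+1)(\tau_l-\tau_j).$$

Define $Y^N_t=x_j$ on $[\tau_j,\tau_{j+1})$, and $Y^N_1=\pi_Ng$. By (8), $|w(Y_t^N)|\le C^{|w|}$ whenever $N\ge|w|$. Fix a free ultrafilter on $\mathbb N$, and let $Y_t$ be the coordinatewise limit of $Y^N_t$ along it. Then $Y_t\in\mathcal G$, $Y_0=1$ and $Y_1=g$.

If $s<t$ correspond to indices $j<l$, then
$$(Y^N_s)^{-1}Y^N_t=(x_j^{-1}x_{j+1})(x_{j+1}^{-1}x_l).$$
The first factor has norm at most $1/N$, and $\tau_l-\tau_{j+1}\le t-s$. If the indices coincide, the increment is $1$. In the limit,
$$|w(Y_{s,t})|\le\big((C^p+1)(t-s)\big)^{|w|/p}\quad\text{for every word }w.\tag{11}$$

So $\pi_{\lfloor p\rfloor}Y$ is a $p$-rough path. By uniqueness of the extension, $Y$ is its full lift, and **its signature is $g$**. By (8), its $p$-variation with respect to $\|\cdot\|_{\lfloor p\rfloor}$ is at most $C$. This proves sufficiency in Theorem A.

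We record one more property of $Y$. Let $0=t_0<\dots<t_{l+1}=1$ satisfy $Y_{t_j}\ne Y_{t_{j+1}}$ for all $j$. For a set of $N$ in the ultrafilter, these times correspond to distinct indices of the chain. Hence (7) gives
$$\prod_j|F_j(Y_{t_j,t_{j+1}})|\le\rho_g(F)\qquad(F\in\mathcal W^{l+1}).\tag{12}$$

## 5. Necessity of the estimate

Put $\alpha=1/p$ and $N=\lfloor p\rfloor$, so that $\alpha(N+1)>1$. By dilation and reparametrisation, it suffices to treat a path with $\alpha$-Hölder norm at most $1$. Extend it to $\mathbb R$ as a constant on each side of $[0,1]$. In this section $K\ge1$ denotes constants depending only on $p$ and $d$.

### 5.1 Local estimates

Regard elements of $\mathcal W$ as functions on $\mathcal G$, so that $\diamond$ is the pointwise product and $\emptyset$ is the constant $1$. Let $|v|_l$ be the $\ell^1$ norm of the degree-$l$ part of $v$. Define $(\Gamma_{s,t}v)(y)=v(S_{s,t}y)$. This is a shuffle homomorphism, and
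$$|\Gamma_{s,t}w|_l\le K(t-s)^{\alpha(|w|-l)}\quad\text{for words with }l\le|w|\le2N.\tag{13}$$

Let $J_tu$ be the part of degree less than $N$ of the function $y\mapsto u(S_ty)$. Put $R_{s,t}u=J_tu-\Gamma_{s,t}J_su$. For a compact interval $I$ of length $h$, define the seminorm
$$\|u\|_I=\max_{0\le l<N}\Big(h^{\alpha l}\sup_{t\in I}|J_tu|_l+h^{\alpha N}\sup_{s<t\text{ in }I}\frac{|R_{s,t}u|_l}{(t-s)^{\alpha(N-l)}}\Big).$$
It is finite, increases with $I$, and dominates $|u(S_t)|$ for $t\in I$. Also $\|\emptyset\|_I=1$. The next lemma consists of the usual controlled path estimates.

**Lemma 5.** *For $u,v\in\mathcal W$, a letter $i$ and $s\in I$,*
$$\|u\diamond v\|_I\le K\|u\|_I\|v\|_I,\qquad\|ui-(ui)(S_s)\|_I\le Kh^\alpha\|u\|_I.$$

*Proof.* By scaling, take $h=1$.

In degrees below $N$ we have
$$J_t(u\diamond v)=(\Gamma_{s,t}J_su+R_{s,t}u)\diamond(\Gamma_{s,t}J_sv+R_{s,t}v).$$
So $R_{s,t}(u\diamond v)$ consists of terms containing a factor $R$, together with $\Gamma_{s,t}$ applied to the part of $J_su\diamond J_sv$ of degree at least $N$. By (13), the degree-$l$ part of each is at most $K\|u\|_I\|v\|_I(t-s)^{\alpha(N-l)}$. This proves the first bound.

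For the second, Chen's identity gives $\Gamma_{s,t}(vi)=(vi)(S_{s,t})+(\Gamma_{s,t}v)i$. Put $\Xi_{s,t}=((J_su)i)(S_{s,t})$. For $s<r<t$,
$$|\Xi_{s,t}-\Xi_{s,r}-\Xi_{r,t}|=|((R_{s,r}u)i)(S_{r,t})|\le K\|u\|_I(t-s)^{\alpha(N+1)}.$$
The error $\epsilon_{s,t}=(ui)(S_t)-(ui)(S_s)-\Xi_{s,t}$ is $O_u((t-s)^{\alpha(N+1)})$, again by Chen's identity. Summing the last display over dyadic subdivisions (the sewing lemma) therefore gives
$$|\epsilon_{s,t}|\le K\|u\|_I(t-s)^{\alpha(N+1)}.$$
In degrees below $N$,
$$J_t(ui)=(ui)(S_t)+(J_tu)i,\qquad R_{s,t}(ui)=\epsilon_{s,t}+(R_{s,t}u)i+\Gamma_{s,t}q_s,$$
where $q_s$ is the degree-$N$ part of $(J_su)i$. The second bound follows from these identities and (13). ∎

### 5.2 Estimates for the two products

Let $u^\sharp\in\mathcal W\otimes\mathcal W$ be the function $(x,y)\mapsto u(x^{-1}y)$. Define a bilinear operation by
$$(a\otimes b)*_i(a'\otimes b')=(a\otimes b')\diamond(\emptyset\otimes z-z\otimes\emptyset),\qquad z=(b\diamond a')\,i.$$
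Clearly $(u\diamond v)^\sharp=u^\sharp\diamond v^\sharp$. By (3) and transfer, $(uiv)^\sharp=u^\sharp*_iv^\sharp$.

For $Z\in\mathcal W\otimes\mathcal W$, let $\|Z\|_{I,I'}$ be the infimum of $\sum\|a_r\|_I\|b_r\|_{I'}$ over representations $Z=\sum a_r\otimes b_r$. For $\lambda>0$, let $h=h(\lambda)$ be the integer power of $2$ with $\frac12<\lambda h\le1$. With $I_j=[jh,(j+1)h]$, put
$$n_h(Z,m)=\sup_{j\in\mathbb Z}\|Z\|_{I_j,I_{j+m}},\qquad\|Z\|_\lambda=\sum_{m\ge0}e^{-\lambda hm}\,n_h(Z,m).$$
Note that $\|\emptyset^\sharp\|_\lambda\le3$.

**Lemma 6.** *For all $\lambda,\mu,\nu>0$,*
$$\|Z*_iZ'\|_\lambda\le K\lambda^{-\alpha}\|Z\|_\lambda\|Z'\|_\lambda,\qquad\|Z\diamond Z'\|_{\mu+\nu}\le K\|Z\|_\mu\|Z'\|_\nu.$$

*Proof.* Take consecutive cells, labelled $I_0,\dots,I_m$, with junction points $s_1<\dots<s_m$. For $m\ge1$, split $\emptyset\otimes z-z\otimes\emptyset$ as
$$\big(z(S_{s_1})-z\big)\otimes\emptyset+\sum_{l=1}^{m-1}\big(z(S_{s_{l+1}})-z(S_{s_l})\big)\,\emptyset\otimes\emptyset+\emptyset\otimes\big(z-z(S_{s_m})\big).$$
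This writes $*_i$ as a sum of $m+1$ bilinear maps, one for each cell. By Lemma 5, the map for $I_l$ sends $(a\otimes b,\,a'\otimes b')$ to an element whose $\|\cdot\|_{I_0,I_m}$ seminorm is at most
$$Kh^\alpha\|a\|_{I_0}\|b\|_{I_l}\|a'\|_{I_l}\|b'\|_{I_m}.$$
For $m=0$, the same bound follows by subtracting from $z$ a value $z(S_s)$ with $s\in I_0$. Hence
$$n_h(Z*_iZ',m)\le Kh^\alpha\sum_{l=0}^mn_h(Z,l)\,n_h(Z',m-l).$$
Summing with the weights $e^{-\lambda hm}$ gives the first estimate.

For the second, assume $\mu\ge\nu$ and let $h=h(\mu+\nu)$. Lemma 5 gives
$$n_h(Z\diamond Z',m)\le K\,n_h(Z,m)\,n_h(Z',m).$$
For any power of two $h'\ge h$, two $h$-cells at offset $m$ lie in two $h'$-cells at an offset $m'\ge0$ with $|m'h'-mh|<h'$. Taking $h'=h(\nu)$ gives
$$\sup_me^{-\nu hm}n_h(Z',m)\le e\|Z'\|_\nu.$$
For $h'=h(\mu)\le2h$, each $m'$ arises from at most three values of $m$, so
$$\sum_me^{-\mu hm}n_h(Z,m)\le3e\|Z\|_\mu.$$
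Multiplying these two bounds finishes the proof. ∎

For homogeneous $u$, put $\Lambda(u)=\sup_{\lambda>0}\lambda^{\alpha|u|}\|u^\sharp\|_\lambda$. Write $k=|u|$, $l=|v|$ and $n=k+l$. For a constant $K$, fixed from now on, Lemma 6 gives
$$\Lambda(\emptyset)\le3,\qquad\Lambda(uiv)\le K\Lambda(u)\Lambda(v),\qquad\Lambda(u\diamond v)\le K\min(k,l)\binom nk^{\alpha}\Lambda(u)\Lambda(v).\tag{14}$$
In the last inequality $k,l\ge1$. It uses $\mu=\lambda k/n$, $\nu=\lambda l/n$ and the Stirling bound $n^n/(k^kl^l)\le3\min(k,l)\binom nk$.

### 5.3 Induction

A series-parallel $u$ is the sum of the words read along the linear extensions of a labelled series-parallel poset. Shuffle corresponds to disjoint union. The product $uv$ corresponds to placing every element of $u$ below every element of $v$. Deleting an element preserves this class of posets.

Fix such a poset for $u$, and let $\phi(u)$ be its number of non-maximal elements. With $A=9K$, we claim that
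$$\Lambda(u)\le A^{2n-1}\,n^{-1}\,2^{\phi(u)}\,(\#u)^\alpha\qquad(n=|u|\ge1).\tag{15}$$
For a letter $i=\emptyset i\emptyset$, this follows from (14). For the inductive step, let $|u|=k\ge1$, $|v|=l\ge1$ and $n=k+l$.

*Shuffle.* Here $\phi$ is additive and $\#(u\diamond v)=\binom nk\,\#u\,\#v$. Since $\min(k,l)/(kl)\le2/n$ and $2K\le A$, (14) gives (15) for $u\diamond v$.

*Concatenation.* Here $\#(uv)=\#u\,\#v$. If $k=1$, use $\Lambda(uv)\le3K\Lambda(v)$ and $1/l\le2/n$.

Let $k\ge2$, and suppose $u$ has $M$ maximal elements. For each of them, $x$, let $i_x$ be its label and let $u_x$ be the result of deleting it. Then $uv=\sum_xu_x\,i_x\,v$, with $\#u_x\le\#u$ and $\phi(u_x)\le\phi(u)$. So
$$\Lambda(uv)\le KM\,\frac{A^{2n-4}}{(k-1)l}\,2^{\phi(u)+\phi(v)}\,(\#(uv))^\alpha.$$
We have $(k-1)l\ge n/3$, $M\le2^M$ and $\phi(uv)=M+\phi(u)+\phi(v)$. This proves (15).

Finally take $\lambda=n$. The cells containing $0$ and $1$ can be chosen at an offset $m$ with $mh\le1$. Hence
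$$|u(S_1)|\le e^n\|u^\sharp\|_{\lambda}\le e^nn^{-\alpha n}\Lambda(u)\le(2eA^2)^n\operatorname{vol}(u)^\alpha.$$
This completes the proof of Theorem A. ∎

## 6. Proofs of the other results

### Proof of Theorem B

A path of length $\ell$ has $\|n!\,g_n\|\le\ell^n$, so $L\le\ell$.

Conversely, suppose $L<\infty$. Then $|w(g)|\le C^{|w|}/|w|!$ for some $C$ and all words $w$. The triangle inequality gives (2) with $p=1$. Let $Y$ be the path of Section 4.

Take covectors $\xi_j$ of norm one, and let $F_j=\xi_j^{\diamond n_j}$. Then $w_j\diamond F_j^{\diamond m}$ is $(mn_j)!$ times a sum of polynomially many (in $m$) elementary tensors of bounded norm. Our norms dominate the injective norm, so Stirling's formula gives
$$\rho_g(F)\le L^n\prod_j(n_j/n)^{n_j}.$$
By (12) and (4), $\sum_j|\xi_j(Y_{t_j,t_{j+1}})|\le L$ for every partition, since repeated consecutive values of $Y$ can be discarded. Choosing norming covectors shows that $\pi_1Y$ has length at most $L$. ∎

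### Proof of Proposition C

Let $e_1,e_2$ be the basis vectors dual to the letters $\mathtt1,\mathtt2$. For $0<\varepsilon_k\le1$, put
$$h_k=\exp(ke_1)\exp(\varepsilon_ke_2)\exp(-ke_1),\qquad g^{(k)}=h_1\cdots h_k.$$
Level $n$ of $g^{(k)}-g^{(k-1)}$ has $\ell^1$ norm at most $\varepsilon_kR_k^n/n!$, where $R_k=\sum_{j\le k}(2j+1)$. Since $a_n^{1/n}\to\infty$, we can choose $\varepsilon_k$ with $\varepsilon_kR_k^n\le2^{-k}a_n$ for all $n\ge1$. Then $g^{(k)}$ converges to some $g\in\mathcal G$ with the required decay.

By (3), $\langle g,(\mathtt1^{\diamond m})\,\mathtt2\rangle=\sum_k\varepsilon_kk^m$. This grows faster than any exponential in $m$, so (2) fails for every $p$. ∎

### Proof of Theorem D

Approximate the path by Lipschitz paths as in Section 3. By Section 5, their signatures satisfy (2) with a common constant. The moments of their distributions $T^{\mathbf i}$ converge to those for $g$. By (6), the Fourier transforms converge pointwise, and by Lemma 1 they have a common polynomial bound. So the distributions converge weakly, and (5) implies
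$$\Sigma_k\subset\{(\pi_NS_{t_1},\dots,\pi_NS_{t_k}):t_1\le\dots\le t_k\}.\tag{16}$$

Take $N$ at least as large as the degrees of the $F_j$ and $w_j$. Apply (9) with every index selected and $Q_j=x^{w_j}$. Lemma 2 and (16) give the inequality "$\le$".

By (16), each $Y_t^N$ lies in $\pi_NS([0,1])$. By compactness, $Y_t\in S([0,1])$. Since $S$ is a homeomorphism onto its image, $Y=S\circ\sigma$ for a continuous $\sigma$ with $\sigma(0)=0$ and $\sigma(1)=1$.

Given $0<t_1<\dots<t_k<1$, the intermediate value theorem gives $s_1<\dots<s_k$ with $\sigma(s_j)=t_j$. Applying (12) at these times bounds $\prod_j|F_j(S_{t_j,t_{j+1}})|$ by $\rho_g(F)$. Coinciding times follow by continuity. ∎

### The Friz–Prömel norms

Fix norms on the tensor levels $1,\dots,\lfloor p\rfloor$, and put $\|x\|=\max_l|x_l|^{1/l}$. This is equivalent to the Carnot–Carathéodory norm used in [FP]. Let $\delta=1/p$, $r\in[p,\infty]$ and $\theta=\delta-1/r$. The Riesz-type variation is
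$$\|\mathbf X\|_{V^{\delta,r}}=\sup_{\text{partitions}}\Big\|\Big(\frac{\|\mathbf X_{t_j,t_{j+1}}\|}{(t_{j+1}-t_j)^\theta}\Big)_j\Big\|_{\ell^r}.$$
It is the $p$-variation for $r=p$ and the $\delta$-Hölder norm for $r=\infty$.

For $r>p$ it depends on the parametrisation. We therefore use the signature $\hat g$ of the canonical time-augmented path $(t,\mathbf X_t)$ [FV, §9.4], with time letter $\mathtt0$. Put $\beta(a,b)=\max_{0\le\tau\le1}\tau^a(1-\tau)^b$.

**Corollary 7.** *For every $p$-rough path, the following holds in $[0,\infty]$:*
$$\|\mathbf X\|_{V^{\delta,r}}=\sup\Big(\rho_{\hat g}(F)\prod_j\frac{(n/n_j)^{n_j/r}}{\beta(\theta n_j,b_j)}\Big)^{1/n}.$$
*The supremum is over finite sequences $F_j=\ell_j^{\diamond a_j}\diamond(\emptyset-\mathtt0)^{\diamond b_j}$. Here $\ell_j$ is a unit functional on one of the levels $1,\dots,\lfloor p\rfloor$, the $a_j,b_j\ge0$ are integers, $n_j=a_j\deg\ell_j$, and $n=\sum n_j>0$.*

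*If $\mathbf X$ is reduced, no time coordinate is needed for the $p$-variation. With all $b_j=0$,*
$$\|\mathbf X\|_{p\text{-var}}=\sup\Big(\rho_g(F)\prod_j(n/n_j)^{n_j/p}\Big)^{1/n}.$$

*Proof.* The augmented path is reduced, so Theorem D applies to it. For a partition, put $\tau_j=t_{j+1}-t_j$ and $c_j=|\ell_j(\mathbf X_{t_j,t_{j+1}})|^{1/\deg\ell_j}\,\tau_j^{-\theta}$, with $c_j=0$ if $\tau_j=0$. The quantity to be maximised is the $n$-th root of
$$\prod_jc_j^{n_j}(n/n_j)^{n_j/r}\cdot\prod_j\frac{\tau_j^{\theta n_j}(1-\tau_j)^{b_j}}{\beta(\theta n_j,b_j)}.$$
The second product is at most $1$. If all $\tau_j>0$, replace $n_j$ by $mn_j$ and take $b_j=\lfloor m\theta n_j(1-\tau_j)/\tau_j\rfloor$. The $mn$-th root of the second product then tends to $1$ as $m\to\infty$. The first formula follows from (4) on choosing norming functionals $\ell_j$. The second follows directly from Theorem D and (4). ∎

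### Proof of Theorem E

Necessity follows from Theorem A by taking expectations.

Conversely, give $\mathcal W$ the semi-inner product $(v,v')\mapsto\varphi(v\diamond v')$. Let $u$ be series-parallel and put $b=C^{|u|}\operatorname{vol}(u)^{1/p}$. Expanding $v\diamond v$ into words and using (1) and (2) gives $\|u^{\diamond m}\diamond v\|\le c_vb^m$.

By Cauchy–Schwarz, $\|u\diamond v\|^2\le\|u^{\diamond2}\diamond v\|\,\|v\|$. For $\|v\|\le1$, iteration gives
$$\|u\diamond v\|^{2^j}\le\|u^{\diamond2^j}\diamond v\|\le c_v\,b^{2^j}.$$
So multiplication by $u$ has norm at most $b$.

Thus $\mathcal W$ acts by commuting bounded self-adjoint operators on the associated Hilbert space. Their joint spectral measure at the vector $\emptyset$ is a probability measure with mean $\varphi$. It is carried by shuffle characters satisfying (2).

By Section 4, each such character is the endpoint of a $\mathcal G$-valued path that starts at $1$ and satisfies (11). These paths form a compact metrisable space under uniform convergence of each coordinate, and the endpoint map is continuous. It therefore has a Borel section over its image. Pushing the measure forward by this section gives the required random rough path. ∎
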